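\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip{\flushleft\it #1}\medskip}

\begin{document}

\title[Salem sets from symmetric Markov processes]{Salem sets from symmetric Markov processes:\\ Kahane's problem on level sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

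\begin{abstract}
We prove that the set of times at which a symmetric Markov process visits a fixed Borel set is almost surely a Salem set. This answers Kahane's question on level sets for all Borel functions of such processes. In particular, the exceptional times of critical dynamical percolation on the triangular lattice have Fourier dimension $31/36$. The proof rests on an exponential inequality for oscillating sums that requires no independence, no spectral gap and no moments. The same inequality shows that the Fourier dimension of every continuous additive functional equals its correlation dimension.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies Fourier decay on the set of times at which a random process is in a prescribed set of states. A Borel subset of $\R$ is a \emph{Salem set} if its Fourier dimension $\dim_F$ equals its Hausdorff dimension $\dim_H$ (see \S\ref{sec-dim} for the definitions). The usual proofs that a random set is Salem obtain cancellation from independence or from explicit Gaussian formulas. We show that, for sets of times, \emph{detailed balance} is enough.

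Informally, our main task is to prove that the measures $\nu$ which a reversible process generates on the time interval $[0,1]$ satisfy
\[
\sup_{|\xi|\asymp 2^j}|\widehat\nu(\xi)|^2\lesssim j\sum_{I}\nu(I)^2 ,
\]
where $I$ runs over the dyadic intervals of length $2^{-j}$. The sum is bounded by a constant times the mean of $|\widehat\nu|^2$ over $[-2^j,2^j]$. So the inequality says that no frequency exceeds the mean by more than a logarithmic factor.

Our framework is the following. Let $S$ be a Polish space and $m$ a nonzero locally finite Borel measure on $S$. Let $\Omega$ be the space of c\`adl\`ag paths $[0,\infty)\to S$, with coordinates $X_t$, shifts $\theta_t$ and filtration $\mathscr F_t=\sigma(X_r:r\le t)$. A \emph{symmetric Markov process} is a Borel family $(\PP_x)_{x\in S}$ of probability measures on $\Omega$ with $\PP_x(X_0=x)=1$ such that:
\begin{itemize}
\item $\E_x[\Psi\circ\theta_t\mid\mathscr F_t]=\E_{X_t}[\Psi]$ for all $t\ge0$ and all Borel $\Psi\ge0$;
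\item the operators $P_tf(x)=\E_x[f(X_t)]$ satisfy $\int fP_th\dd m=\int hP_tf\dd m$ for all Borel $f,h\ge0$.
\end{itemize}
We put $\PP=\int\PP_x\,m(\mathrm dx)$ and write $\E$ for the integral with respect to $\PP$. The words ``almost surely'' mean outside a $\PP$-null set, also when $m$ is infinite. For a Borel set $A\subset S$, we set
\[
Z_A:=\{t\ge0: X_t\in A\}.
\]

\subsection{Background on Kahane's problem}
Kahane proved that Brownian and fractional Brownian images of compact sets are Salem sets \cite{Kah85}. In 1993 he raised the corresponding problem for graphs and level sets \cite{Kah93}. Shieh and Xiao \cite[Question~2.15]{SX06} formulate it as follows: \emph{are the graph and level sets of a stochastic process such as fractional Brownian motion Salem sets?}

For fractional Brownian graphs the answer is negative, by Fraser, Orponen and Sahlsten \cite{FOS14}; see also \cite{FS18}. For level sets, positive answers have been obtained for particular processes. The Brownian case is due to Kahane \cite{Kah83}. There the level set is essentially the range of a subordinator, an object whose Fourier analysis goes back to Kahane and Mandelbrot \cite{KM65}. The zero set of fractional Brownian motion was treated by Fouch\'e and Mukeru \cite{FM13} and Mukeru \cite{Muk18}, through the Fourier transform of its local time.

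A level set of a \emph{function} of a Markov process has, in general, neither a renewal structure nor an explicit local time. A central example is dynamical percolation \cite{HPS97}, in which the sites or bonds of a lattice are resampled at the times of independent Poisson clocks. Schramm and Steif \cite{SS10} showed that, for critical site percolation on the triangular lattice, there are exceptional times at which an infinite cluster exists. Garban, Pete and Schramm \cite{GPS10} proved that these times have Hausdorff dimension $31/36$, and Hammond, Pete and Schramm \cite{HPS15} constructed a local time on them. We know of no earlier positive lower bound for the Fourier dimension of this set.

A related question asks whether the Fourier dimension of a given random measure equals its correlation dimension $\dim_2$. Garban and Vargas \cite{GV23} asked this for Gaussian multiplicative chaos. It has been answered for cascades \cite{CHQW24,CLS24} and for Gaussian chaos \cite{LQT24}, using the independence built into these models.

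In this paper, we answer the level set part of Kahane's question affirmatively for every Borel function of every symmetric Markov process.

\subsection{Main results}

\begin{theorem}\label{thm-salem}
Let $X$ be a symmetric Markov process and let $A\subset S$ be a Borel set. Almost surely, for every open set $J\subset(0,\infty)$,
\[
\dim_F(Z_A\cap J)=\dim_H(Z_A\cap J).
\]
In particular, $Z_A$ is almost surely a Salem set.
\end{theorem}

The theorem needs no heat kernel bounds, no self-similarity and no ergodicity. The common value of the two dimensions may be random, and one does not need to know it.

By an \emph{additive functional} we mean a random locally finite non-negative measure $\nu$ on $[0,\infty)$, without atoms, with the following properties for all $r,t\ge0$:
\begin{itemize}
\item $\nu([0,t])$ agrees almost surely with an $\mathscr F_t$-measurable variable;
\item $\nu([r,r+t])=\nu([0,t])\circ\theta_r$ almost surely.
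\end{itemize}
This includes all finite positive continuous additive functionals in the sense of \cite{FOT11}, such as local times. Let $\mathscr D_j$ be the partition of $[0,1)$ into half-open intervals of length $2^{-j}$.

\begin{theorem}\label{thm-af}
Let $\nu$ be an additive functional of a symmetric Markov process, and let $\kappa$ be its restriction to $[0,1]$. Almost surely, for all sufficiently large $j$,
\begin{equation}\label{eq-sz}
\sup_{2^{j-2}\le|\xi|\le2^{j-1}}|\widehat\kappa(\xi)|\le31\Big(j\sum_{I\in\mathscr D_j}\kappa(I)^2\Big)^{1/2}.
\end{equation}
Consequently, $\dim_F\kappa=\dim_2\kappa$ almost surely on the event $\{\kappa\ne0\}$.
\end{theorem}

\begin{remark*}
Symmetry cannot be replaced by stationarity. The motion $X_t=X_0+t$ preserves Lebesgue measure on $\R$. If $A$ is the middle-third Cantor set and $X_0<0$, then $Z_A$ is a translate of $A$, which has Fourier dimension zero.

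The null set in Theorem~\ref{thm-salem} must also depend on $A$. Brownian motion in $\R^4$ has no double points, so every compact set of times equals $Z_A$ for a set $A$ depending on the path.
\end{remark*}

\subsection{Level sets and exceptional times}

\begin{corollary}\label{cor-level}
Suppose that $\PP_x(X_t\in\cdot)\ll m$ for all $t>0$. Then the conclusion of Theorem~\ref{thm-salem} holds $\PP_x$-almost surely. In particular, for every Borel map $F:S\to\R^d$ and every $a\in\R^d$, the level set $\{t:F(X_t)=a\}$ is $\PP_x$-almost surely a Salem set.
\end{corollary}

This applies, from every starting point, to symmetric L\'evy processes with transition densities, to Brownian motion on stochastically complete manifolds, and to uniformly elliptic symmetric diffusions in divergence form with measurable coefficients.

\begin{corollary}\label{cor-perc}
In critical dynamical percolation, the following hold almost surely.
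\begin{enumerate}
\item For site percolation on the triangular lattice, the set $\mathcal E$ of times at which there is an infinite cluster is a Salem set of dimension $31/36$. In the upper half-plane, the corresponding set is a Salem set of dimension $5/9$.
\item For bond percolation on $\mathbb Z^2$, the corresponding set is a Salem set of positive dimension.
\item On the triangular lattice, the restriction to $[0,1]$ of the local time of \cite{HPS15} is either zero or has Fourier dimension $31/36$.
\end{enumerate}
\end{corollary}

The usual consequences of Fourier decay follow. By the criterion of \cite{DEL63}, the set $\mathcal E$ contains numbers that are normal in every base. Since $31/36>2/3$, it supports a measure whose threefold convolution has a continuous density, so $\mathcal E+\mathcal E+\mathcal E$ contains an interval.

\subsection{Outline of the proof of Theorem~\ref{thm-salem}}

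\subsubsection{The upper bound}
The inequality $\dim_F\le\dim_H$ is classical and holds for every Borel set. All the work concerns the opposite inequality.

\subsubsection{The lower bound via an exponential inequality}
Cut $[0,1)$ into $n=2^j$ intervals of length $\delta=2^{-j}$. For an additive functional, $\widehat\kappa(\xi)$ becomes a sum $\sum_{k<n}z^kF\circ\theta_{k\delta}$, where $z=e^{-2\pi i\xi\delta}$ and $F$ depends only on the path up to time $\delta$. The key estimate is the following.

\begin{theorem}\label{thm-exp}
Let $\delta>0$ and $n\ge1$, and let $z\in\mathbb C$ satisfy $|z|=1$ and $|1-z|\ge1$. Let $F:\Omega\to\mathbb C$ and $M:\Omega\to[0,\infty)$ be $\mathscr F_\delta$-measurable, with $|F|\le M$. Then, for every non-negative $g\in L^2(m)$,
\begin{equation}\label{eq-exp}
\E\Big[g(X_0)g(X_{n\delta})\exp\Big(\sum_{k=0}^{n-1}\big(\Real(z^kF)-25M^2\big)\circ\theta_{k\delta}\Big)\Big]\le2\|g\|_{L^2(m)}^2 .
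\end{equation}
\end{theorem}

The proof of the lower bound has three ingredients.
\begin{itemize}
\item \emph{Oscillation against dissipation.} We write the left side of \eqref{eq-exp} with a product of Feynman--Kac operators and follow the $L^2$ norm along the product. After a summation by parts, the first-order terms involve only the change of the function in one step. By symmetry, this change is controlled by the norm lost in that step. This proves Theorem~\ref{thm-exp}, and a union bound then gives Theorem~\ref{thm-af}.
\item \emph{A capacity dichotomy.} For a compact set $K\subset S$, either $Z_K$ has small Hausdorff dimension, or it carries an additive functional of finite energy (Proposition~\ref{prop-dich}).
\item \emph{From positive probability to almost every path.} The additive functional may vanish on many paths, and no zero--one law is available. We therefore apply the dichotomy only to those states from which $Z_K$ has a chance of carrying no measure with Fourier decay. The second alternative then contradicts Theorem~\ref{thm-af} (Proposition~\ref{prop-null}).
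\end{itemize}

Several ideas here have earlier sources. The use of reversibility in place of independence goes back to the forward--backward martingale decomposition of Lyons and Zheng \cite{LZ88}; see also the work of Naor, Peres, Schramm and Sheffield on Markov type \cite{NPSS06}. Feynman--Kac operators are a standard tool for concentration under a spectral gap \cite{Lez98}. The form of \eqref{eq-exp} is that of the self-normalized inequalities in \cite{PKL04}, and the factor $\sqrt j$ arises as in Salem and Zygmund \cite{SZ54}. Dyadic localization of Fourier coefficients and summation by parts are also used by Lin, Qiu and Tan \cite{LQT24}, where distinct intervals are combined through conditional independence. The dichotomy is a variant of the classical construction of equilibrium measures \cite{FOT11}; see \cite{Kho08} for capacities and exceptional times on trees.

\section{Preliminaries}

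\subsection{Fourier dimension and correlation dimension}\label{sec-dim}
All measures are non-negative. For a finite measure $\kappa$ on $\R$ and $0\le s\le1$, put
\[
\widehat\kappa(\xi)=\int e^{-2\pi i\xi t}\,\kappa(\mathrm dt),\qquad
\|\kappa\|_{(s)}=\sup_{\xi\in\R}\,(1+|\xi|)^{s/2}|\widehat\kappa(\xi)| .
\]
We call $\kappa$ \emph{$s$-decaying} if $\kappa\ne0$ and $\|\kappa\|_{(s)}<\infty$. The supremum of such $s\in[0,1]$ is $\dim_F\kappa$. For a Borel set $Z$, we let $\dim_FZ$ be the supremum of $\dim_F\kappa$ over nonzero $\kappa$ whose support is a compact subset of $Z$. The empty set has both dimensions equal to $0$. One always has (see \cite[Chapter~3]{Mat15})
\begin{equation}\label{eq-FH}
\dim_FZ\le\dim_HZ .
\end{equation}

We say that $Z$ \emph{carries} $\kappa$ if $\kappa(\R\setminus Z)=0$, and that $Z$ is \emph{$s$-thin} if it carries no $s$-decaying measure. Subsets of $s$-thin sets are $s$-thin.

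For a nonzero measure $\kappa$ on $[0,1]$ without atoms, set
\[
S_j(\kappa)=\sum_{I\in\mathscr D_j}\kappa(I)^2,\qquad \dim_2\kappa=\liminf_{j\to\infty}\frac{\log_2S_j(\kappa)}{-j}.
\]
Write $I_\alpha(\kappa)=\iint|t-r|^{-\alpha}\kappa(\mathrm dt)\kappa(\mathrm dr)$ for the $\alpha$-energy. Then
\begin{equation}\label{eq-Sj}
2^{-j}\kappa([0,1])^2\le S_j(\kappa)\le\kappa([0,1])^2,\qquad S_j(\kappa)\le2^{-j\alpha}I_\alpha(\kappa).
\end{equation}
Majorizing $\one_{\{|t-r|\le2^{-j}\}}$ by a multiple of a Fej\'er kernel gives
\[
S_j(\kappa)\le C\,2^{-j}\int_{|\xi|\le2^j}|\widehat\kappa(\xi)|^2\dd\xi ,
\]
and hence
\begin{equation}\label{eq-F2}
\dim_F\kappa\le\dim_2\kappa\le1 .
\end{equation}

\begin{lemma}\label{lem-cut}
Let $0<s\le1$ and let $\kappa$ be $s$-decaying.
\begin{enumerate}
\item Let $0\le\chi\in C_c^\infty(\R)$ and $\chi_r(t)=\chi((t-t_0)/r)$. Then $\sup_{r>0}\|\chi_r\kappa\|_{(s)}<\infty$.
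\item If $D\subset\R$ is countable and $0<s'<s$, there is an $s'$-decaying measure whose support lies in $(\supp\kappa)\setminus D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $|\widehat{\chi_r}(\xi)|\le Cr(1+r|\xi|)^{-2}$. Hence $|\widehat{\chi_r}*\widehat\kappa|$ is at most $C\|\kappa\|_{(s)}$ times the Hardy--Littlewood maximal function of $(1+|\xi|)^{-s/2}$. Since $s/2<1$, this maximal function is at most $C(1+|\xi|)^{-s/2}$.

(2) Take $0\le\chi\le1$ with $\chi=1$ near $0$. As $\widehat\kappa$ tends to zero, $\kappa$ has no atoms. By (1),
\[
\|\chi_r\kappa\|_{(s')}\le(\chi_r\kappa)(\R)^{1-s'/s}\,\|\chi_r\kappa\|_{(s)}^{s'/s}\longrightarrow0\qquad(r\to0).
\]
Enumerate $D$ as $t_1,t_2,\dots$, and put $\kappa_0=\kappa$. Inductively let $\kappa_k=(1-\chi_{r_k})\kappa_{k-1}$, with the cutoff centered at $t_k$. Choose $r_k$ so small that $\|\kappa_{k-1}-\kappa_k\|_{(s')}\le2^{-k-1}\kappa(\R)$. Each $\kappa_k$ is again $s$-decaying, so the induction continues. The decreasing limit of the $\kappa_k$ has mass at least $\kappa(\R)/2$, is $s'$-decaying, and vanishes near every $t_k$.
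\end{proof}

\subsection{Symmetric Markov processes}\label{sec-markov}
We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of the real space $L^2(m)$, whose elements are always represented by Borel functions. We use the following elementary properties.
\begin{itemize}
\item[(P1)] Symmetry and $P_t1=1$ give $mP_t=m$. So $\PP$ is invariant under every $\theta_t$, and $X_t$ has distribution $m$ under $\PP$.
\item[(P2)] The $P_t$ are self-adjoint contractions of $L^2(m)$. If $f$ is bounded, continuous and vanishes off a set of finite measure, then $\langle f,P_tf\rangle\to\|f\|^2$ as $t\to0$, by right-continuity of the paths. Such $f$ are dense, so the semigroup is strongly continuous. Thus $P_t=e^{tL}$, where $-L$ is non-negative and self-adjoint. In particular $0\le P_t\le1$ as operators. Since $(1-\lambda)^2\le1-\lambda^2$ on $[0,1]$,
\begin{equation}\label{eq-diss}
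\|f-P_tf\|^2\le\|f\|^2-\|P_tf\|^2 .
\end{equation}
\item[(P3)] For $f\in L^2(m)$ we have $\E[f(X_r)f(X_t)]=\langle f,P_{|t-r|}f\rangle$. This is non-negative and non-increasing in $|t-r|$.
\item[(P4)] For $c>0$, the process $(X_{ct})_{t\ge0}$ is again a symmetric Markov process. Together with (P1), this transfers almost sure statements from one time interval to any other.
\item[(P5)] If $K\subset S$ is closed, then
\[
\overline Z_K:=\{t\ge0:X_t\in K\text{ or }X_{t-}\in K\}
\]
is closed, and $\overline Z_K\setminus Z_K$ is countable. Here $X_{0-}=X_0$.
\end{itemize}
Outside \S\ref{sec-exp}, the letter $g$ denotes a fixed Borel function with $0<g\le1$ and $\int g\dd m<\infty$.

\subsection{Measurable selection and Frostman's lemma}\label{sec-meas}
The space $\Omega$ is Polish in the Skorokhod topology, and $X_t(\omega)$ and $\theta_t\omega$ are jointly Borel in $(t,\omega)$. Hence $(\omega,\kappa)\mapsto\kappa(Z_A(\omega)\cap J)$ is Borel, where $\kappa$ ranges over the probability measures on a compact interval and $J$ is an interval.

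Let $\mathcal R$ be a Borel subset of a product of two Polish spaces. Its projection on the first factor is universally measurable. Moreover, there is a universally measurable map on this projection whose graph lies in $\mathcal R$ \cite[Theorems~18.1 and~21.10]{Kec95}.

Let $\HH^\beta$ denote Hausdorff measure, $0<\beta<1$. By Frostman's lemma \cite[Theorem~8.8]{Mat95} and the mass distribution principle, a Borel set $Z\subset\R$ satisfies $\HH^\beta(Z)>0$ if and only if it carries a probability measure $\kappa$ with
\begin{equation}\label{eq-frost}
\sup\big\{\kappa(I)/|I|^\beta: I\text{ a bounded open interval}\big\}<\infty .
\end{equation}
It follows that, for every bounded interval $J$, the events $\{\HH^\beta(Z_A\cap J)>0\}$ and $\{Z_A\cap J\text{ is $s$-thin}\}$ are universally measurable.

\section{The exponential inequality and the proof of Theorem~\ref{thm-af}}

\subsection{Proof of Theorem~\ref{thm-exp}}\label{sec-exp}
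We proceed in five steps and write $P=P_\delta$.

\step{Step 1. Truncation and linearization.}

Set
\[
H=\min\{M,1/12\},\qquad G=F\,\one_{\{M\le1/12\}},\qquad w_k=1+\Real(z^kG)-12H^2 .
\]
Then $|G|\le H$ and $|w_k-1|\le2H\le1/6$. It follows that
\begin{equation}\label{eq-w2}
w_k^2\le1+2\Real(z^kG)-20H^2 .
\end{equation}
We claim that
\begin{equation}\label{eq-wlow}
\log w_k\ge\Real(z^kF)-25M^2 .
\end{equation}
Recall that $\log(1+y)\ge y-y^2$ for $|y|\le1/2$. If $M\le1/12$, this gives $\log w_k\ge\Real(z^kF)-16M^2$. If $M>1/12$, then $w_k=11/12$, so $\log w_k\ge-13/144$. In this case $\Real(z^kF)-25M^2\le-13M^2\le-13/144$. This proves \eqref{eq-wlow}.

Define non-negative functions in $L^2(m)$ by backward induction:
\[
u_n=g,\qquad u_k(x)=\E_x[w_k\,u_{k+1}(X_\delta)]\quad(0\le k<n).
\]
By the Markov property and \eqref{eq-wlow}, the left side of \eqref{eq-exp} is at most $\langle g,u_0\rangle$. So it suffices to prove that
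\begin{equation}\label{eq-goal}
B:=\max_{0\le k\le n}\|u_k\|^2\le\tfrac32\|g\|^2 .
\end{equation}

\step{Step 2. The balance of the norm in one step.}

For $0\le k<n$, put $Y_k=w_k\,u_{k+1}(X_\delta)$ and
\[
D_k=\E\big[(Y_k-u_k(X_0))^2\big],\quad R_k=\E\big[H^2u_{k+1}(X_\delta)^2\big],\quad\Phi_k=\E\big[G\,u_{k+1}(X_\delta)^2\big].
\]
Since $u_k(x)=\E_x[Y_k]$, we have $\|u_k\|^2=\E[Y_k^2]-D_k$. By \eqref{eq-w2} and (P1),
\begin{equation}\label{eq-balance}
\|u_k\|^2-\|u_{k+1}\|^2\le2\Real(z^k\Phi_k)-20R_k-D_k .
\end{equation}

\step{Step 3. The change of the function in one step.}

Write $a=u_{k+1}$. As $|w_k-1|\le2H$, we have $\E[(Y_k-a(X_\delta))^2]\le4R_k$. By Jensen's inequality under each $\PP_x$, this gives $\|u_k-Pa\|\le2\sqrt{R_k}$.

Next, $Pa(x)$ minimizes $c\mapsto\E_x[(a(X_\delta)-c)^2]$. Hence \eqref{eq-diss} yields
\begin{align*}
\|a-Pa\|^2&\le\|a\|^2-\|Pa\|^2=\E\big[(a(X_\delta)-Pa(X_0))^2\big]\\
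&\le\E\big[(a(X_\delta)-u_k(X_0))^2\big]\le\big(2\sqrt{R_k}+\sqrt{D_k}\big)^2 .
\end{align*}
Adding the two bounds, we obtain
\begin{equation}\label{eq-change}
\|u_{k+1}-u_k\|\le\sqrt{D_k}+4\sqrt{R_k}.
\end{equation}

\step{Step 4. The variation of the first-order term.}

For $1\le k<n$,
\[
\Phi_k-\Phi_{k-1}=\E\big[G\cdot(u_{k+1}-u_k)(X_\delta)\cdot(u_{k+1}+u_k)(X_\delta)\big].
\]
The Cauchy--Schwarz inequality, (P1), the bound $|G|\le H$ and \eqref{eq-change} give
\begin{equation}\label{eq-var}
\begin{split}
2|\Phi_k-\Phi_{k-1}|&\le2\big(\sqrt{D_k}+4\sqrt{R_k}\big)\big(\sqrt{R_k}+\sqrt{R_{k-1}}\big)\\
&\le D_k+14R_k+6R_{k-1}.
\end{split}
\end{equation}

\step{Step 5. Summation by parts.}

For $0\le l<n$, we have the identity
\[
(1-z)\sum_{k=l}^{n-1}z^k\Phi_k=z^l\Phi_l-z^n\Phi_{n-1}+\sum_{k=l+1}^{n-1}z^k(\Phi_k-\Phi_{k-1}).
\]
Now $|1-z|\ge1$ and $|\Phi_k|\le B/12$. So \eqref{eq-var} implies
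\[
2\Big|\sum_{k=l}^{n-1}z^k\Phi_k\Big|\le\frac B3+\sum_{k=l}^{n-1}(D_k+20R_k).
\]
Summing \eqref{eq-balance} over $l\le k<n$, we find $\|u_l\|^2\le\|g\|^2+B/3$. This also holds for $l=n$. Taking the maximum over $l$ proves \eqref{eq-goal}, and hence Theorem~\ref{thm-exp}.\qed

\subsection{Derivation of Theorem~\ref{thm-af} from Theorem~\ref{thm-exp}}
The measure $\mathbb Q=g(X_0)g(X_1)\,\PP$ is finite and has the same null sets as $\PP$. Fix $j\ge2$, put $\delta=2^{-j}$ and $n=2^j$, and write $S_j=S_j(\kappa)$. Consider the triples $(\xi,\lambda,\zeta)$ with
\[
\xi\in2^{-j}\mathbb Z\cap[2^{j-2},2^{j-1}],\qquad\lambda\in\{2^{-j},2^{-j+1},\dots,2^j\},\qquad\zeta\in\{\pm1,\pm i\}.
\]
There are at most $4^{j+1}(2j+1)$ of them. For each triple, take $z=e^{-2\pi i\xi\delta}$, so that $|1-z|\ge\sqrt2$, and take $\mathscr F_\delta$-measurable versions of
\[
F=\lambda\zeta\int_{[0,\delta)}e^{-2\pi i\xi t}\,\nu(\mathrm dt),\qquad M=\lambda\,\nu([0,\delta)).
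\]
By additivity, almost surely,
\[
\sum_{k<n}z^kF\circ\theta_{k\delta}=\lambda\zeta\,\widehat\kappa(\xi),\qquad\sum_{k<n}M^2\circ\theta_{k\delta}=\lambda^2S_j .
\]
Theorem~\ref{thm-exp} and Markov's inequality give
\[
\mathbb Q\big(\lambda\Real(\zeta\widehat\kappa(\xi))-25\lambda^2S_j>2j\big)\le2\|g\|^2e^{-2j}.
\]
Since $4<e^2$, the Borel--Cantelli lemma applies. Almost surely, for all large $j$ and all $\xi,\lambda$ as above,
\[
|\widehat\kappa(\xi)|\le\sqrt2\,\big(25\lambda S_j+2j/\lambda\big).
\]

Fix such a path. We may assume $\kappa\ne0$. By \eqref{eq-Sj}, the number $\lambda_0=(2j/(25S_j))^{1/2}$ lies in $[2^{-j},2^{j-1}]$ for large $j$. Choosing $\lambda\in[\lambda_0,2\lambda_0)$ gives $|\widehat\kappa(\xi)|\le30\sqrt{jS_j}$ on the grid.

The function $\widehat\kappa$ is Lipschitz with constant $2\pi\kappa([0,1])$. So passing from the grid to the whole interval costs at most
\[
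2\pi2^{-j}\kappa([0,1])\le2\pi2^{-j/2}\sqrt{S_j},
\]
which is at most $\sqrt{jS_j}$ for large $j$. Negative frequencies follow by conjugation. This proves \eqref{eq-sz}, which implies $\dim_F\kappa\ge\dim_2\kappa$. The opposite inequality is \eqref{eq-F2}.\qed

\section{Construction of additive functionals via capacities}

{\flushleft\bf Notation.} In this section $\alpha\in(0,1)$ is fixed. We put $\Lambda=1-L$ and
\[
\|f\|_-=\|\Lambda^{-(1-\alpha)/2}f\|,\qquad\|u\|_+=\|\Lambda^{(1-\alpha)/2}u\|.
\]
Given non-negative functions $f_n\in L^2(m)$, we write $\nu_n(\mathrm dt)=f_n(X_t)\dd t$.

\begin{proposition}\label{prop-dich}
Let $K\subset S$ be compact, let $V\subset S$ be Borel, and let $\alpha<\beta<1$. At least one of the following holds.
\begin{itemize}
\item[(i)] Almost surely on the event $\{X_t\in V\text{ for a.e. }t\in[0,1]\}$, we have $\HH^\beta(Z_K\cap[0,1))=0$.
\item[(ii)] There are non-negative $f_n\in L^2(m)$, vanishing outside $V$, with $\int f_n\dd m=1$, and there is an additive functional $\nu$, with the following properties. The variables $\nu_n([0,1])$ converge in $L^2(\PP)$. Almost surely, $\nu_n([0,t])\to\nu([0,t])$ for all $t$, the measure $\nu$ is carried by $Z_K$, and its $\alpha$-energy on every bounded interval is finite.
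\end{itemize}
\end{proposition}

We first prove two lemmas, one for each alternative.

\subsection{Limits of occupation measures}
By the spectral theorem,
\begin{equation}\label{eq-gamma}
\int_0^\infty e^{-r}r^{-\alpha}\langle f,P_rf\rangle\dd r=\Gamma(1-\alpha)\|f\|_-^2 .
\end{equation}
Together with (P3), this gives, for $T>0$ and $f\in L^2(m)$,
\begin{equation}\label{eq-energy}
T^{-\alpha}\,\E\Big[\Big(\int_0^Tf(X_t)\dd t\Big)^2\Big]\le\int_0^T\!\!\int_0^T\frac{\langle f,P_{|t-r|}f\rangle}{|t-r|^\alpha}\dd t\dd r\le C_T\|f\|_-^2 ,
\end{equation}
where $C_T=2Te^T\Gamma(1-\alpha)$.

\begin{lemma}\label{lem-limit}
Let $F_n\subset S$ be decreasing closed sets with intersection $K$. Let $f_n\ge0$ vanish outside $F_n$ and satisfy $\sup_n\|f_n\|_-<\infty$. Suppose that $\nu_n([0,t])$ has almost surely a finite limit for each rational $t>0$. Then there is an additive functional $\nu$ such that, almost surely:
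\begin{itemize}
\item $\nu_n([0,t])\to\nu([0,t])$ for all $t$;
\item $\nu$ has finite $\alpha$-energy on bounded intervals;
\item $\supp\nu\subset\overline Z_K$, and $\nu$ is carried by $Z_K$.
\end{itemize}
\end{lemma}

\begin{proof}
Almost surely, $\nu_n$ converges vaguely to a locally finite measure $\nu$. By \eqref{eq-energy}, we have $\E[I_\alpha(\nu_n|_{[0,T)})]\le C_T\|f_n\|_-^2$. Lower semicontinuity of the energy and Fatou's lemma give $\E[I_\alpha(\nu|_{[0,T)})]<\infty$. So $\nu$ has no atoms, and $\nu_n([0,t])\to\nu([0,t])$ for all $t$. We set $\nu=0$ on the exceptional null set. The two defining properties of an additive functional hold for $\nu_n$, and by (P1) they pass to the limit.

Let $t\in\supp\nu$ and fix $k$. Every neighborhood of $t$ has positive $\nu_n$-measure for large $n$, so it meets $Z_{F_k}$. By (P5), $X_t$ or $X_{t-}$ lies in $F_k$. The sets $F_k$ decrease, so $t\in\overline Z_K$. Finally, $\nu$ does not charge the countable set $\overline Z_K\setminus Z_K$.
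\end{proof}

\subsection{A covering estimate}
Let $\HH^\beta_\infty$ denote Hausdorff content, which has the same null sets as $\HH^\beta$.

\begin{lemma}\label{lem-cover}
Let $\alpha<\beta<1$ and $\|u\|_+<\infty$. For $t\in[0,1)$, let $v_j(t)$ be the average of $r\mapsto u(X_r)$ over the interval of $\mathscr D_j$ containing $t$. There is a random variable $\Theta(u)\ge0$ with $\E[\Theta(u)]\le C(\alpha,\beta)\|u\|_+^2$ such that, almost surely,
\[
\HH^\beta_\infty\big(\{t\in[0,1):\limsup_jv_j(t)\ge1\}\big)\le\Theta(u).
\]
\end{lemma}

\begin{proof}
Put $d_0=v_0$ and $d_j=v_j-v_{j-1}$ for $j\ge1$. Let $a_j=c\,2^{-j(\beta-\alpha)/4}$, with $c$ chosen so that $\sum_{j\ge0}a_j=1/2$. If $\limsup_j v_j(t)\ge1$, then $|d_j(t)|>a_j$ for some $j$. The function $d_j$ is constant on the intervals of $\mathscr D_j$, and $|d_j|>a_j$ on at most $2^ja_j^{-2}\int_0^1d_j^2$ of them. So the content is at most
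\[
\Theta(u):=\sum_{j\ge0}2^{j(1-\beta)}a_j^{-2}\int_0^1d_j(t)^2\dd t .
\]

We have $\E\int_0^1d_0^2\le\|u\|^2\le\|u\|_+^2$. Since $1-e^{-y}\le y^{1-\alpha}$ for $y\ge0$,
\[
\E\big[(u(X_t)-u(X_r))^2\big]=2\langle u,(1-P_{|t-r|})u\rangle\le2|t-r|^{1-\alpha}\|u\|_+^2 .
\]
For $j\ge1$, orthogonality of the $d_j$ and Jensen's inequality then give
\[
\E\int_0^1d_j^2\le\E\int_0^1\big(u(X_t)-v_{j-1}(t)\big)^2\dd t\le2\cdot2^{-(j-1)(1-\alpha)}\|u\|_+^2 .
\]
Thus $\E[\Theta(u)]\le C\|u\|_+^2\sum_j2^{-j(\beta-\alpha)/2}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-dich}}
We may assume $K\ne\varnothing$. Let $U_n$ be the open $1/n$-neighborhood of $K$, and set
\[
\mathcal C_n=\Big\{f\in L^2(m):f\ge0,\ f=0\text{ outside }U_n\cap V,\ \int f\dd m=1\Big\}.
\]
These sets are convex and decreasing. So the numbers $e_n=\inf_{f\in\mathcal C_n}\|f\|_-^2$, with $\inf\varnothing=\infty$, increase to a limit $e_\infty\le\infty$.

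\step{Case 1. If $e_\infty=\infty$, then {\rm(i)} holds.}

We claim that, for large $n$, there is a function $u_n$ with
\begin{equation}\label{eq-un}
u_n\ge1\quad m\text{-a.e. on }U_n\cap V,\qquad\|u_n\|_+^2\le1/e_n .
\end{equation}
If $m(U_n\cap V)=0$, take $u_n=0$. Otherwise $0<e_n<\infty$ for large $n$. Let $b_n$ be the element of least norm in the $L^2(m)$-closure of the convex set $\Lambda^{-(1-\alpha)/2}\mathcal C_n$. Then $\|b_n\|^2=e_n$, and
\[
\langle b_n,\Lambda^{-(1-\alpha)/2}f\rangle\ge e_n\qquad\text{for all }f\in\mathcal C_n .
\]
Put $u_n=e_n^{-1}\Lambda^{-(1-\alpha)/2}b_n$. Then $\|u_n\|_+^2=1/e_n$ and $\langle u_n,f\rangle\ge1$ on $\mathcal C_n$. Testing against normalized indicators of subsets of $U_n\cap V$ gives \eqref{eq-un}.

By (P1) and Fubini's theorem, the path almost surely spends zero time in any given $m$-null set. So, almost surely on the event in (i), we have $u_n(X_t)\ge1$ for a.e. $t\in Z_{U_n}\cap[0,1)$.

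By right-continuity, each $t\in Z_K$ satisfies $[t,t+\varepsilon)\subset Z_{U_n}$ for some $\varepsilon>0$. Such a point either lies in the interior of $Z_{U_n}$ or is the left endpoint of a component of that interior. There are only countably many points of the second kind. At a point of $[0,1)$ of the first kind, the dyadic averages of $u_n(X_\cdot)$ are eventually at least $1$. Lemma~\ref{lem-cover} therefore gives
\[
\HH^\beta_\infty(Z_K\cap[0,1))\le\liminf_n\Theta(u_n)
\]
almost surely on that event. The right side vanishes almost surely, by \eqref{eq-un} and Fatou's lemma.

\step{Case 2. If $e_\infty<\infty$, then {\rm(ii)} holds.}

Choose $f_n\in\mathcal C_n$ with $\|f_n\|_-^2\le e_n+1/n$. For $k\ge n$, the midpoint of $f_n$ and $f_k$ belongs to $\mathcal C_n$. The parallelogram law gives
\[
\|f_n-f_k\|_-^2\le2(e_\infty-e_n)+4/n .
\]
Passing to a subsequence, we may assume that $\sum_n\|f_{n+1}-f_n\|_-<\infty$. By \eqref{eq-energy}, for each $t>0$ the variables $\nu_n([0,t])$ converge almost surely and in $L^2(\PP)$. Now apply Lemma~\ref{lem-limit}, taking for $F_n$ the closures of the corresponding neighborhoods of $K$.\qed

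\section{The main part of the proof of Theorem~\ref{thm-salem}}

The lower bound in Theorem~\ref{thm-salem} will be derived in \S\ref{sec-final} from the next two propositions. The first treats compact targets, and the second reduces Borel targets to compact ones.

\begin{proposition}\label{prop-null}
Let $K\subset S$ be compact and let $0<s<\beta<1$. Almost surely, if $Z_K\cap(0,2)$ is $s$-thin, then $\HH^\beta(Z_K\cap[0,1))=0$.
\end{proposition}

\begin{proposition}\label{prop-compact}
For every Borel set $A\subset S$, there are compact sets $K_1,K_2,\ldots\subset A$ with the following property. Almost surely, whenever $\beta\in(0,1)$ is rational and $J\subset(0,\infty)$ is open with $\HH^\beta(Z_A\cap J)>0$, we have $\HH^\beta(Z_{K_n}\cap J)>0$ for some $n$.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop-null}}
Fix $\alpha\in(s,\beta)$ and let
\[
\mathcal B=\{Z_K\cap(0,2)\text{ is $s$-thin}\}.
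\]

\step{Step 1. A function that detects thinness.}

By \S\ref{sec-meas}, the event $\{Z_K\cap(0,1)\text{ is $s$-thin}\}$ contains a Borel set $\mathcal N$ from which it differs by a null set. By (P1), for each fixed $t\in[0,1]$,
\begin{equation}\label{eq-BN}
\theta_t\omega\in\mathcal N\quad\text{for almost every }\omega\in\mathcal B .
\end{equation}
To allow for an infinite measure $m$, we introduce the weights
\[
W=\int_0^\infty e^{-r}g(X_r)\dd r,\qquad W'=\int_1^\infty e^{-r}g(X_r)\dd r .
\]
Then $W\in L^2(\PP)$ by Minkowski's inequality, and
\begin{equation}\label{eq-W}
0<W'\le W\circ\theta_t\le eW\qquad(0\le t\le1).
\end{equation}
Define the Borel function
\[
\varphi(x)=\E_x[\one_{\mathcal N}W].
\]

\step{Step 2. On $\mathcal B$, the function $\varphi$ stays away from zero along the path.}

Let $\eta>0$ and let $T\subset[0,1]$ be finite. Let $\tau$ be the first $t\in T$ with $\varphi(X_t)\le\eta$, and put $\tau=\infty$ if there is none. By \eqref{eq-BN}, \eqref{eq-W} and the Markov property,
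\begin{align*}
\E\big[g(X_0)W'\one_{\mathcal B}\one_{\{\tau<\infty\}}\big]
&\le\sum_{t\in T}\E\big[g(X_0)\one_{\{\tau=t\}}\cdot(\one_{\mathcal N}W)\circ\theta_t\big]\\
&=\sum_{t\in T}\E\big[g(X_0)\one_{\{\tau=t\}}\,\varphi(X_t)\big]\le\eta\int g\dd m .
\end{align*}
By monotone convergence, the same bound holds with $\{\tau<\infty\}$ replaced by the event that $\varphi(X_t)\le\eta$ for some $t$ in a given countable subset of $[0,1]$.

We apply this to the set $T_y$ of points of $[0,1]$ that differ from $y$ by a rational number. A subset of $[0,1]$ of positive Lebesgue measure meets $T_y$ for almost every $y\in[0,1]$. Let $\mathcal A_\eta$ be the event that $\{t\in[0,1]:\varphi(X_t)\le\eta\}$ has positive Lebesgue measure. Integrating over $y$, we obtain
\[
\E\big[g(X_0)W'\one_{\mathcal B\cap\mathcal A_\eta}\big]\le\eta\int g\dd m .
\]
Since $g(X_0)W'>0$, the event $\mathcal B\cap\bigcap_{k\ge1}\mathcal A_{1/k}$ is null.

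It is therefore enough to show that, for each $\eta>0$, alternative (i) of Proposition~\ref{prop-dich} holds with $V=\{\varphi>\eta\}$. Suppose instead that (ii) holds, with functions $f_n$, measures $\nu_n$ and limit $\nu$. We derive a contradiction by estimating the mass that $\nu_n$ gives to the random set
\[
\mathcal T(\omega)=\{t\in[0,1]:\theta_t\omega\in\mathcal N\}.
\]

\step{Step 3. The lower estimate for $\nu_n(\mathcal T)$.}

The function $f_n$ is a probability density that vanishes outside $\{\varphi>\eta\}$. By \eqref{eq-W}, the Markov property and (P1),
\begin{equation}\label{eq-lower}
e\,\E[W\nu_n(\mathcal T)]\ge\int_0^1\E\big[f_n(X_t)\cdot(\one_{\mathcal N}W)\circ\theta_t\big]\dd t=\int f_n\varphi\dd m\ge\eta .
\end{equation}

\step{Step 4. The upper estimate for $\nu_n(\mathcal T)$.}

The measure $\nu$ has finite $\alpha$-energy on $[0,2]$, and $\alpha>s$. By Theorem~\ref{thm-af}, (P4) and \eqref{eq-Sj}, the restriction $\nu|_{[0,2]}$ is almost surely zero or $s$-decaying. Fix a path for which this and the almost sure conclusions of (ii) hold.

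Let $t\in\mathcal T$, so that $Z_K\cap(t,t+1)$ is $s$-thin. Then $\nu((t,t+1))=0$. Indeed, otherwise Lemma~\ref{lem-cut}(1) would give a smooth cutoff $\chi$, supported in $(t,t+1)$, such that $\chi\nu$ is $s$-decaying. This measure would be carried by $Z_K\cap(t,t+1)$.

If $\mathcal T\ne\varnothing$, put $t_0=\inf\mathcal T$. The intervals $(t,t+1)$ with $t\in\mathcal T$ cover $(t_0,t_0+1)$, and $\nu$ has no atoms. Hence $\nu([t_0,t_0+1])=0$. Since $\mathcal T\subset[t_0,t_0+1]$,
\[
\nu_n(\mathcal T)\le\nu_n([t_0,t_0+1])\longrightarrow0 .
\]

Thus $W\nu_n(\mathcal T)\to0$ almost surely. These variables are dominated by $W\nu_n([0,1])$. The dominating sequence converges almost surely and in $L^1(\PP)$, because $W\in L^2(\PP)$ and $\nu_n([0,1])$ converges in $L^2(\PP)$. By the generalized dominated convergence theorem, $\E[W\nu_n(\mathcal T)]\to0$. This contradicts \eqref{eq-lower}.\qed

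\subsection{Proof of Proposition~\ref{prop-compact}}
There are countably many rational $\beta$, and every open set is a countable union of bounded open intervals with rational endpoints. So it suffices to find a sequence of compact sets for one $\beta$ and one such interval $J$.

Let $\mathcal R$ be the Borel set of pairs $(\omega,\kappa)$ in which $\kappa$ is a probability measure on the closure of $J$ that satisfies \eqref{eq-frost} and is carried by $Z_A(\omega)\cap J$. Its projection is $\Omega_0=\{\HH^\beta(Z_A\cap J)>0\}$. By \S\ref{sec-meas}, there is a universally measurable selection $\omega\mapsto\kappa_\omega$ on $\Omega_0$. The formula
\[
\sigma(D)=\E\big[g(X_0)\one_{\Omega_0}\,\kappa_\omega(Z_D(\omega))\big]
\]
defines a finite Borel measure on $S$ with $\sigma(S\setminus A)=0$. By inner regularity, there are compact sets $K_n\subset A$ with $\sigma(S\setminus\bigcup_nK_n)=0$.

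For almost every $\omega\in\Omega_0$, the measure $\kappa_\omega$ is then carried by $\bigcup_nZ_{K_n}$. So it charges $Z_{K_n}\cap J$ for some $n$, and \eqref{eq-frost} gives $\HH^\beta(Z_{K_n}\cap J)>0$.\qed

\section{Proof of Theorem~\ref{thm-salem} and of its corollaries}\label{sec-final}

Theorem~\ref{thm-salem} is the combination of the upper bound \eqref{eq-FH} and the following lemma.

\subsection{Lower bound for the Fourier dimension}

\begin{lemma}
Almost surely, $\dim_F(Z_A\cap J)\ge\dim_H(Z_A\cap J)$ for every open set $J\subset(0,\infty)$.
\end{lemma}

\begin{proof}
Take the sets $K_n$ of Proposition~\ref{prop-compact}. By Proposition~\ref{prop-null} and (P4), almost surely, for all $n$ and all rational $a\ge0$, $\delta>0$ and $0<s<\beta<1$,
\begin{equation}\label{eq-impl}
\HH^\beta(Z_{K_n}\cap[a,a+\delta))>0\ \Longrightarrow\ Z_{K_n}\cap(a,a+2\delta)\text{ is not $s$-thin}.
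\end{equation}
Fix a path for which this and the conclusion of Proposition~\ref{prop-compact} hold.

Let $J$ be open and let $0<s'<\dim_H(Z_A\cap J)$. Choose rational numbers with $s'<s<\beta<\dim_H(Z_A\cap J)$. Then $\HH^\beta(Z_K\cap J)>0$ for some $K=K_n$. The set $J$ is a countable union of intervals $[a,a+\delta)$ with $a,\delta$ rational and $[a,a+2\delta]\subset J$. For one of them, the hypothesis of \eqref{eq-impl} holds. So $Z_K\cap(a,a+2\delta)$ carries an $s$-decaying measure.

By (P5), the support of this measure lies in $\overline Z_K\cap[a,a+2\delta]$. Apply Lemma~\ref{lem-cut}(2) with the countable set $D=\overline Z_K\setminus Z_K$. We obtain an $s'$-decaying measure whose support is a compact subset of $Z_A\cap J$. Hence $\dim_F(Z_A\cap J)\ge s'$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor-level}}
Let $\Omega_1$ be a Borel set with $\PP$-null complement on which the conclusion of Theorem~\ref{thm-salem} holds. Then $\PP_y(\Omega_1)=1$ for $m$-a.e. $y$. By the Markov property and absolute continuity, $\PP_x$-almost surely $\theta_t\omega\in\Omega_1$ for all rational $t>0$. For such a path and any open $J\subset(0,\infty)$,
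\begin{align*}
\dim_H(Z_A\cap J)&=\sup_t\dim_H\big(Z_A\cap J\cap(t,\infty)\big)\\
&=\sup_t\dim_F\big(Z_A\cap J\cap(t,\infty)\big)\le\dim_F(Z_A\cap J),
\end{align*}
where $t$ ranges over the positive rationals. Equality follows from \eqref{eq-FH}. For level sets, take $A=F^{-1}(\{a\})$.\qed

\subsection{Proof of Corollary~\ref{cor-perc}}
Let $S$ be the space of configurations with the product topology, and let $m$ be the critical product measure. Dynamical percolation has c\`adl\`ag paths in $S$ and is symmetric with respect to $m$. The existence of an infinite cluster is a Borel event.

By \cite[\S1.4]{GPS10}, the three sets in (1) and (2) almost surely have Hausdorff dimension $31/36$, Hausdorff dimension $5/9$, and positive Hausdorff dimension, respectively. So (1) and (2) follow from Theorem~\ref{thm-salem}.

For (3), let $F_n$ be the closed set of configurations in which the origin is connected to distance $n$. Put
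\[
f_n=\lim_{R\to\infty}\frac{m(F_R\mid\text{the configuration in the ball of radius }n)}{m(F_R)} .
\]
Hammond, Pete and Schramm \cite[\S1.2]{HPS15} prove that $\int_a^bf_n(X_t)\dd t$ converges almost surely for every interval $[a,b]$. The limit is, by definition, their local time $\nu$.

Quasi-multiplicativity of the one-arm probabilities gives $f_n\le C\one_{F_n}/m(F_n)$. The decorrelation estimate of \cite[Equation~(9.2)]{GPS10}, in the form recalled in \cite[\S1.5]{HPS15}, states that for every $\varepsilon>0$,
\[
\PP(X_0\in F_n,\ X_t\in F_n)\le C_\varepsilon\,t^{-5/36-\varepsilon}\,m(F_n)^2\qquad(n\ge1,\ 0<t\le1).
\]
By \eqref{eq-gamma} and (P3), it follows that $\sup_n\|f_n\|_-<\infty$ for every $\alpha<31/36$. Lemma~\ref{lem-limit} shows that $\nu$ is an additive functional with locally finite $\alpha$-energy for all these $\alpha$. It also shows that $\supp\nu$ is contained in the union of $\mathcal E$ and a countable set.

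Let $\kappa=\nu|_{[0,1]}$. Almost surely on $\{\kappa\ne0\}$, Theorem~\ref{thm-af}, \eqref{eq-Sj} and \eqref{eq-FH} give
\[
\frac{31}{36}\le\dim_2\kappa=\dim_F\kappa\le\dim_H(\supp\kappa)\le\frac{31}{36}.
\]
This proves (3).\qed

\end{document}
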